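# Finite-time blow-up for the dynamical Euler elastica

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth closed inextensible elastic curve in $\mathbb R^3$ which moves with no external force and develops infinite curvature and infinite tension in finite time. This answers in the negative the global regularity question of Burchard and Thomas. We also show that the clamped fiber of Grothaus and Marheineke, started straight and at rest, can blow up under a force that is $C^\infty$ in space and time.

## 1. Introduction

An inextensible elastic fiber $r(s,t)\in\mathbb R^3$ with tension $\lambda(s,t)$ obeys
$$r_{tt}=(\lambda r_s)_s-r_{ssss}+f,\qquad |r_s|=1. \tag{1.1}$$
We have scaled the physical constants to $1$ and the length to $2\pi$. For $f=0$ the energy $\frac12\int(|r_t|^2+|r_{ss}|^2)\,ds$ is conserved. It is subcritical for the scaling of the equation, so one might expect smooth solutions to be global.

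**Previous results.** If a rotational inertia term is added, planar solutions are global (Caflisch–Maddocks [4]; see [11] for higher dimensions). For (1.1) itself, Koiso [10] proved short-time existence for closed curves. Burchard and Thomas [3] proved local well-posedness for closed curves with $(r,r_t)\in H^{7/2}\times H^{3/2}$. They left global existence open, and asked whether "infinite tension can develop in a finite time".

For a clamped fiber, Grothaus and Marheineke [9] proved that a time discretization converges, along a subsequence, to a generalized weak solution. Bartels [2] studied a related scheme. Deliyianni and Webster [6] obtained global strong solutions of a truncated cantilever model, with strong damping and small data. To my knowledge, neither global regularity nor blow-up was known for (1.1) with closed or clamped–free ends.

**New results.** Let $\mathbb T=\mathbb R/2\pi\mathbb Z$.

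**Theorem 1.** *There are $T<\infty$ and a solution $(r,\lambda)\in C^\infty(\mathbb T\times[0,T))$ of (1.1) with $f=0$, consisting of embedded closed curves, with the following properties.*

1. *There are $c>0$, times $t_n\uparrow T$ and intervals $I_n$ shrinking to $s=0$ such that $\int_{I_n}|r_{ss}(s,t_n)|^2ds\ge c$.*
2. *$\limsup_{t\uparrow T}\lambda(0,t)=+\infty$ and $\liminf_{t\uparrow T}\lambda(0,t)=-\infty$.*

In particular the curvature is unbounded, and the solution has no strong limit at $T$ even in the energy space $H^2\times L^2$.

The problem of [9] is (1.1) on $[-\pi,\pi]$ with
$$\begin{gathered}r(s,0)=(s-\pi)e_1,\qquad r_t(s,0)=0,\\ r=0,\ r_s=e_1\ \text{ at }s=\pi,\qquad r_{ss}=r_{sss}=0,\ \lambda=0\ \text{ at }s=-\pi.\end{gathered}\tag{1.2}$$
Here the force is the only datum.

**Theorem 2.** *There is $f\in C_c^\infty([-\pi,\pi]\times(0,\infty))$ such that (1.1)–(1.2) has a unique smooth solution on a finite interval $[0,T)$, and this solution has properties 1 and 2.*

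The solutions are non-planar and specially tuned. We make no claim about planar motion, small energy or generic data.

**Idea of the proof.** Suppose that $u$, $Y$ and a scalar $\Lambda$ satisfy $|u|=1$ and
$$u_t=(\Lambda u-Y)_{ss},\qquad Y_t=u_{ss}+\Lambda u_t,\qquad \Lambda_{ss}=|u_s|^2\Lambda+u\cdot Y_{ss}.\tag{1.3}$$
Then $r_s=u$, $r_t=(\Lambda u-Y)_s$ and $\lambda=\Lambda_t$ solve (1.1) with $f=0$.

We place small helical wave packets, of geometrically increasing frequency, on disjoint intervals of a straight part of the fiber. They interact only through $\Lambda$, and this interaction does not weaken at high frequency. Their amplitudes obey an ODE with orbits that carry all the energy from one packet to the next (Section 2).

A packet that has given up its energy is left unstable, so the errors in its shape grow. We control them by returning the energy to the old packets again and again (Section 3). The net drift to high frequency is then so slow that each new packet can grow from a seed far smaller than any power of its frequency. This gives an extremely accurate approximate solution (Section 4), which we correct by integrating backward in time (Section 5).

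Chaining heteroclinic orbits to move energy to high frequencies is an idea I take from [5] and from Ghisi and Gobbino [7, 8]. The latter obtain blow-up for a forced Kirchhoff equation with a specially constructed nonlinearity. We also use the anti-integrable limit [1], Wegner's eigenvalue argument [14], and backward construction from approximate solutions as in Merle [12].

## 2. The amplitude equations

For frequencies $\omega_j>0$ and *modes* $X_j=(q_j,p_j)\in\mathbb R^2$, consider
$$\dot X_j=\omega_jA(\Lambda)X_j,\qquad A(\Lambda)=\begin{pmatrix}-\Lambda&1\\-1-\Lambda^2&\Lambda\end{pmatrix},\qquad \Lambda=\frac{q\cdot p}{1+|q|^2}.\tag{2.1}$$
With $y=p-\Lambda q$ and $\Omega=\operatorname{diag}(\omega_j)$, this reads $\dot q=\Omega y$, $\dot p=\Omega(\Lambda y-q)$, $\Lambda=q\cdot y$. It conserves $H=\frac12(|q|^2+|y|^2+\Lambda^2)$.

On the level $2H=V^2$, the *simple mode* $a$ is the periodic orbit through $X_a=(V,0)$ on which all other modes vanish. Along it $\Lambda$ is not constant. Orbits near the simple modes cross the section $\{q\cdot p=0,\ |q|\approx V\}$ twice per oscillation. Every second crossing is called a *return*, and $\mathcal P$ denotes the return map on the energy level.

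**Lemma 2.1.** *There are $V$, $\rho>1$ and a compact neighborhood $\mathcal I$ of $\rho$ such that the following holds for the two-mode system whenever $\omega_b/\omega_a$ or $\omega_a/\omega_b$ lies in $\mathcal I$. Both simple modes give hyperbolic fixed points of $\mathcal P$. There is a transversal heteroclinic orbit $\Gamma_{ab}$ from $a$ to $b$, depending continuously on the frequencies.*

*Proof.* Fix a large $\mathsf k$. Take $\Omega=\operatorname{diag}(1,1+\epsilon)$ with $\epsilon=3\mathsf k/(4V^2\log V)$, and let $V\to\infty$. Write
$$q=Re,\qquad e=(\cos\phi,\sin\phi),\qquad y=\frac{w}{\sqrt{1+R^2}}\,e+\frac{\ell}{R}\,e^\perp,\qquad \ell=\frac{VI}{2\log V}.$$
Then $V^2=R^2+w^2+\ell^2/R^2$. Put $(R,w)=Q(\sin\vartheta,\cos\vartheta)$, so that the section is $\vartheta=\pi/2$. Below, $o(1)$ refers to the $C^1$ norm in $(\phi,I)$ on bounded sets, uniformly in $\vartheta$.

Let $\Omega_{ik}$ be the entries of $\Omega$ in the basis $(e,e^\perp)$, so $\Omega_{12}=\frac\epsilon2\sin2\phi$. Let $G=\sqrt{1+R^{-2}}$, and let a prime denote $\sqrt{1+R^2}\,d/dt$. A direct computation gives
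$$\begin{aligned}R'&=\Omega_{11}w+\Omega_{12}G\ell,& R\phi'&=\Omega_{12}w+\Omega_{22}G\ell,\\ w'&=-\Omega_{11}R+\ell\phi'/(GR^2),& \ell'&=-GR(\Omega_{12}R^2+\epsilon y_1y_2).\end{aligned}$$
In the region $V^{-1}\le\vartheta\le\pi-V^{-1}$ we have $Q/V=1+o(1)$, $\vartheta'=1+o(1)$ and $|y|\le CV/R$. Hence
$$\frac{d\phi}{d\vartheta}=m_V\,(I+o(1)),\qquad \frac{dI}{d\vartheta}=-\frac{3\mathsf k}4\sin^3\vartheta\,\sin2\phi+o(1)(1+m_V),$$
where
$$m_V(\vartheta)=\frac{\sqrt{1+(V\sin\vartheta)^{-2}}}{2\log V\,\sin\vartheta}.$$
The mass of $m_V$ tends to $1$ and concentrates equally at the two ends of the region.

For the remaining passage near $q=0$, use the variables $q$, $p/V$ and $Vt$. The equations and the bounding surfaces $R/|w|=\tan V^{-1}$ then depend smoothly on $(\epsilon,V^{-2})$. At $\epsilon=V^{-2}=\ell/V=0$, the point $q$ traverses a diameter of the unit disc and crosses these surfaces transversally. So the passage map is smooth in $(\phi,\ell/V,\epsilon,V^{-2})$. For $\epsilon=0$ it commutes with rotations, conserves $\ell$, and adds $\pi+O(\ell/V)$ to $\phi$. Since $\epsilon\log V\to0$, it has the form $(\phi,I)\mapsto(\phi+\pi,I)+o(1)$.

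We have $\int_0^{\pi/2}\sin^3\vartheta\,d\vartheta=\frac23$. Gronwall's inequality, applied to the equations and their first variation, shows that the map between consecutive crossings converges in $C^1$ to
$$I_1=I-\tfrac{\mathsf k}2\sin2\phi,\qquad \phi_+=\phi+\pi+I_1,\qquad I_+=I_1-\tfrac{\mathsf k}2\sin2\phi_+.$$
After removing the shifts by $\pi$, this is the standard map
$$\sin2\phi_i+\mathsf k^{-1}(\phi_{i+1}-2\phi_i+\phi_{i-1})=0.$$
For large $\mathsf k$ its fixed points $\phi=0$ and $\phi=\pi/2$ are hyperbolic. The implicit function theorem gives a solution that is $\ell^2$-close to $(\dots,0,0,\frac\pi2,\frac\pi2,\dots)$. The linearization there is diagonally dominant, so it has no bounded null vector. This heteroclinic orbit is therefore transversal, and it persists under $C^1$-small perturbations.

The points $(\phi,I)=(0,0)$ and $(\pi/2,0)$ are exactly the simple modes. Fix $V$ large, and then vary $\epsilon$ slightly. The reversal $(q,p,t)\mapsto(q,-p,-t)$ gives the opposite connection. ∎

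Fix $\eta_0\in(0,1)$ so small that every choice $\omega_j\in\rho^j[1,1+\eta_0]$ has $\omega_{j+1}/\omega_j\in\mathcal I$.

## 3. A cascade for the amplitude equations

Fix an integer $B$ with $\rho^B\ge4$. For $n\ge n_0$ put
$$M_n=\lfloor\sqrt n\rfloor,\qquad L_n=\lceil n^{4/5}\rceil,\qquad \delta_n=e^{-n^{3/4}},\qquad \varepsilon_n=\exp(-n^32^{\sqrt n}).$$
The symbol $K_n$ stands for $\exp(Cn^{3/5})$, where $C$ may change from line to line. Constants $C,c>0$ never depend on $n_0$, which is taken sufficiently large. We constantly use
$$K_n\ll\delta_n^{-c},\qquad \delta_n^{-C}\ll e^{cL_n},\qquad e^{CL_n}\ll\rho^{cn}.$$

### 3.1 The itinerary

We define a walk on the integers. *Stage* $n\ge n_0$ starts at $n$. It consists of *sweeps* $i=1,\dots,2^{M_n}$, followed by the step $n\to n+1$. Sweep $i$ goes by unit steps from $n$ down to $n-B(1+\nu(i))$ and back, where $2^{\nu(i)}$ is the largest power of $2$ dividing $i$. Stage $n$ has at most $C2^{M_n}$ steps.

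A step $a\to b$ *involves* $a$ and $b$. A *$j$-run* is a string of consecutive steps none of which involves $j$.

**Lemma 3.1.** *Every $j$-run after the first visit to $j$ satisfies $\sum_{a\to b}\rho^{-|a-j|}\le C$, the sum being over its steps.*

*Proof.* A run below $j$ is part of one sweep, and the claim is clear. Consider a run above $j$. A sweep, or part of one, with lowest point $m>j$ contributes at most $C\rho^{j-m}$. The steps $n\to n+1$ contribute at most $C$ in total.

In stage $n$, let $\nu_*\ge0$ be the least integer with $n-B(1+\nu_*)\le j$. If $\nu_*\le M_n$, every $2^{\nu_*}$-th sweep visits $j$. Before the first of these sweeps, and between consecutive ones, there are $2^{\nu_*-1-\nu}$ sweeps with $\nu(i)=\nu<\nu_*$. Each contributes at most $C4^{\nu-\nu_*}$, so their total is bounded. A run meets at most two such stages.

If $\nu_*>M_n$, the same count bounds the whole stage by $C\rho^{j-m_n}$, where $m_n=n-B(1+M_n)>j$. The sequence $m_n$ takes each value at most $C$ times, so these contributions also have bounded sum. ∎

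To a step $a\to b$ of stage $n$, attach the piece of $\Gamma_{ab}$ between its returns numbered $-L_n$ and $L_n$, with all other modes zero. Concatenating these pieces gives a *reference orbit* $X^0(\tau)$, with associated function $\Lambda^0(\tau)$.

The endpoints of steps are *junctions*, and the position of the walk at a junction is the *resting mode*. On both sides of a junction with resting mode $a$, the orbit $X^0$ is within $e^{-cL_n}$ of the point $X_a=(V,0)$. The function $\Lambda^0$ vanishes at junctions, so it is Lipschitz. A step from $a$ has duration comparable to $L_n/\omega_a$, and on it $|\partial_\tau^i\Lambda^0|\le C\omega_a^i$ for $i\le2$. Hence
$$\text{stage $n$ lasts at most }\rho^{-n}e^{C\sqrt n}.\tag{3.1}$$

We use only modes that the walk visits. Mode $j$ is *live* in stage $n$ if $|j-n|\le n^{3/5}$. These stages form its *life*, after which it is *retired*. The life of $j$ has at most $K_j$ steps and lasts at most $K_j/\omega_j$. On each step from $a$ in each stage $n$ of this life, the ratios $\omega_j/\omega_a$ and $\delta_j/\delta_n$ lie in $[K_j^{-1},K_j]$.

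### 3.2 Choice of the frequencies

**Lemma 3.2.** *The $\omega_j\in\rho^j[1,1+\eta_0]$ can be chosen so that, on every $j$-run $[\tau_-,\tau_+]$ in the life of $j$, every $Z=(Z^q,Z^p)$ satisfies*
$$\sup|Z|\le K_j\big(|Z^q(\tau_-)|+|Z^q(\tau_+)|+\|\partial_\tau Z-\omega_jA(\Lambda^0)Z\|_{L^1}\big).\tag{3.2}$$
*Jumps of $Z$ may be included in the $L^1$ norm.*

*Proof.* Choose the $\omega_j$ independently and uniformly at random. On a $j$-run, the function $\Lambda^0$ does not depend on $\omega_j$, up to a time translation. Condition on the other frequencies and rescale time so that $\omega_j$ becomes $\omega\in[1,1+\eta_0]$. Fix $K=\exp(Cj^{3/5})$ bounding the length of the run, its reciprocal, $\|\dot\Lambda^0\|_\infty$, and the number of $j$-runs in the life of $j$.

With $y=p-\Lambda^0q$, the homogeneous equation is
$$\dot q=\omega y,\qquad \dot y=-(\omega+\dot\Lambda^0)q.\tag{3.3}$$
Equivalently $\mathcal L_\omega q=0$, where $\mathcal L_\omega=-\omega^{-1}\partial_\tau^2-\dot\Lambda^0-\omega$. By the min–max principle, each Dirichlet eigenvalue of $\mathcal L_\omega$ decreases in $\omega$ at rate at least $1$, and at most $CK^2$ of them ever enter $[-1,1]$. So the probability that one lies in $[-K^{-4},K^{-4}]$ is at most $CK^{-2}$. The sum of these probabilities over all runs and all $j$ is less than $1$.

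Choose frequencies outside all these events. Then $\|\mathcal L_\omega^{-1}\|_{L^2\to L^2}\le K^4$ on every run. Subtracting primitives of the source terms and an affine function reduces the inhomogeneous problem to a Dirichlet problem for $\mathcal L_\omega$ with bounded right side. The equation converts the $L^2$ bound into a $C^1$ bound. Each operation costs a power of $K$. ∎

### 3.3 Shadowing

Stop the walk after a stage $\bar n>n_0$, and discard the modes not yet visited. All estimates will be uniform in $\bar n$. Call $g=(g_1,g_2)(\tau)$ *admissible* if it is continuous on each closed step, with jumps allowed at junctions, and $|g|\le\delta_n^3$ in stage $n$.

**Proposition 3.3.** *For admissible $g$ there are a function $\sigma$, constant on each step, and continuous functions $X_j$ on the life of each $j$, such that*
$$\frac{dX_j}{dt}=\omega_jA(\Lambda^g)X_j,\qquad \Lambda^g=\frac{q\cdot p+g_1}{1+|q|^2+g_2},\qquad dt=(1+\sigma)\,d\tau.\tag{3.4}$$
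*The sums are over live modes. As functions of $\tau$, $X$ and $\sigma$ depend continuously on $g$. Moreover:*

- **(a)** *$|X-X^0|+|\sigma|\le\delta_n^2$ in stage $n$.*
- **(b)** *For $t'\le t$ in the life of $j$, the propagator $\mathcal U_j$ of $\dot Z=\omega_jA(\Lambda^g)Z$ satisfies*
$$1+\|\mathcal U_j(t,t')\|\le e^{CL_j}|X_j(t)|/|X_j(t')|.$$
- **(c)** *If the life of $j$ starts with a stage $n>n_0$, then $|X_j|\le\varepsilon_n^3$ in that stage.*

*Proof.* We impose two kinds of side condition:

- $p_a=0$ at every junction, where $a$ is the resting mode;
- $q_j=q_j^0$ at both ends of the life of $j$, except for $j=n_0$ at the initial time.

With $m$ modes and $N$ steps, these are $(N+1)+(2m-1)$ conditions. The free parameters, namely the initial values and $\sigma$, also number $2m+N$.

*The linear problem.* Linearize in $(Z,\sigma)$, where $Z=X-X^0$, at $Z=0$, $\sigma=0$, $g=0$. On a step $a\to b$, the pair $(Z_a,Z_b)$ satisfies the variational equation of $\Gamma_{ab}$ with the extra term $\sigma\dot\Gamma_{ab}$. Every other mode satisfies $\partial_\tau Z_j=\omega_jA(\Lambda^0)Z_j$.

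Allow sources (measured in $L^1$ on each step), jumps at junctions, and right sides in the side conditions, all of size at most $D\delta_n^{5/2}$ in stage $n$. For a solution put
$$S=\sup_n\ \delta_n^{-2}\sup_{\text{stage }n}(|Z|+|\sigma|),\qquad \eta_n=\delta_n^{5/2}(D+S).$$
We show $S\le D$ in four steps.

(i) Consider a junction $\tau$ with resting mode $a$, and $j=a\pm1$. The monodromy $\mathbf M$ of mode $j$ along the simple mode $a$ is hyperbolic. For $L_n/2$ returns on either side of $\tau$, the vector $Z_j$ is multiplied by $\mathbf M$ from one return to the next, up to an error $O(\eta_n)$. Estimate its unstable component from the future and its stable component from the past. This gives $|Z_j(\tau)|\le C\eta_n$.

At the first and last junctions only one side is available, but there $Z_j^q$ is prescribed. This suffices: the reversal $p\mapsto-p$ exchanges the two eigenlines of $\mathbf M$, so neither is $\{q=0\}$.

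(ii) A maximal $j$-run in the life of $j$ ends at junctions as in (i) or at ends of the life. By (3.2), $|Z_j|\le K_n\eta_n$ on it.

(iii) The linearized energy $dH(X^0)Z$ changes by $O(\eta_n)$ across each step and each junction. At a junction it equals $VZ_a^q+O(\eta_n)$, and at the last junction $Z_a^q$ is prescribed. Summing backward gives $|Z_a^q|\le K_n\eta_n$ at every junction. The component $Z_a^p$ is prescribed there.

(iv) So $(Z_a,Z_b)=O(K_n\eta_n)$ at both ends of a step $a\to b$. Rescale time so that $\omega_a=1$. At the returns $\tau_i$ of this step, write
$$(Z_a,Z_b)=\theta_i\dot\Gamma_{ab}+\zeta_i+O(K_n\eta_n).$$
Here $\zeta_i$ is tangent to the section within the energy level, and the last term is the energy component. Then $\zeta_{i+1}=D\mathcal P\,\zeta_i+O(K_n\eta_n)$. Along a transversal heteroclinic orbit $D\mathcal P$ has an exponential dichotomy on $\mathbb Z$ (see [13]), so $\zeta_i=O(K_n\eta_n)$. Next,
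$$\theta_{i+1}=\theta_i+\sigma(\tau_{i+1}-\tau_i)+O(K_n\eta_n).$$
Summing in $i$ bounds first $\sigma$ and then all the $\theta_i$.

Altogether $|Z|+|\sigma|\le K_n\eta_n\le\frac12\delta_n^2(D+S)$, so $S\le D$. By the count of conditions, the linear problem is uniquely solvable.

*Proof of (a).* On the ball $S\le1$, the nonlinear remainder, the terms containing $g$, and the defects of $X^0$ at junctions have size at most $K_n\delta_n^3\ll\delta_n^{5/2}$. Their Lipschitz constants with respect to the norm $S$ obey the same bound. The contraction principle gives the solution, its continuous dependence, and (a). In particular, over the life of $j$,
$$\|(1+\sigma)\omega_jA(\Lambda^g)-\omega_jA(\Lambda^0)\|_{L^1(d\tau)}\le K_j\delta_j^2.\tag{3.5}$$

*Proof of (b).* We first bound $\mathcal U_j$ on a step from $a$. Gronwall's inequality gives $\exp(CL_j\omega_j/\omega_a)$. If $\omega_a/\omega_j$ is small, use instead the quantity $y^2+(1+\dot\Lambda^0/\omega_j)q^2$. Under (3.3) its logarithmic derivative is $O(\omega_a^2/\omega_j)$. With (3.5) this gives the bound $C\exp(CL_j\omega_a/\omega_j)$.

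After the first visit to $j$, a run below $j$ has at most $C\sqrt j$ steps. So Lemma 3.1 gives $\|\mathcal U_j\|\le e^{CL_j}$ on every $j$-run after the first visit, as well as on every single step. The inverse obeys the same bound, since $\det\mathcal U_j=1$. At each visit $|X_j|\approx V$. Hence $e^{-CL_j}\le|X_j|\le C$ from the first step involving $j$ onward.

For a junction $\tau$ up to the start of that step, (3.2), (3.5) and the side condition give
$$S_j(\tau):=\sup_{\tau'\le\tau}|X_j(\tau')|\le K_j|X_j(\tau)|.\tag{3.6}$$
Combining these facts, throughout the life of $j$,
$$|X_j(t')|\le e^{CL_j}|X_j(t)|\qquad\text{for }t'\le t.\tag{3.7}$$
Write any solution of the linear equation as $\theta X_j+\theta_\perp X_j^\perp/|X_j|^2$. The Wronskian $\theta_\perp$ is constant, and $|\dot\theta|\le C\omega_j|\theta_\perp|/|X_j|^2$. Integrating and using (3.7) proves (b).

*Proof of (c).* Let $\tau$ be a junction between two sweeps of stage $j-1$, and let $\tau^+$ be the next junction. Apply the argument of (i) to $X_j$ alone, using (3.5). It gives $|X_j(\tau)|\le K_j\delta_j^2S_j(\tau^+)$. By (3.6), $S_j(\tau)\le e^{-1}S_j(\tau^+)$.

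There are $2^{M_{j-1}}-1$ such junctions. So $|X_j|\le C\exp(-2^{M_{j-1}})$ before stage $j-1$. If the life of $j$ starts with stage $n>n_0$, then $j>n-1+(n-1)^{3/5}$. Hence $M_{j-1}\ge\sqrt n+\frac13n^{1/10}$, and (c) follows. ∎

## 4. An approximate solution

We treat the closed curve and the clamped fiber together. For a pair $z=(u,v)$, which stands for $(r_s,r_t)$, put $\|z\|_k=\|u\|_{H^{k+1}}+\|v\|_{H^k}$.

In the clamped case let $u^0=e_1$. In the closed case let $u^0=(\cos\theta,\sin\theta,0)$, where $\theta$ is nondecreasing and of Gevrey class 2, $\theta=0$ for $|s|\le\pi-1.8$, and $\theta(s+\pi)=\theta(s)+\pi$. This is the tangent of an embedded closed convex curve.

**Proposition 4.1.** *There are times $t_n\uparrow T<\infty$, $n\ge n_1$, and smooth functions $\tilde z=(\tilde u,\tilde v)$ and $\tilde\lambda$ for $t_{n_1}\le t<T$, such that $|\tilde u|=1$, $\tilde u\cdot\tilde v_s=0$, and $\sup|\tilde u-u^0|$ is as small as we wish. On $[t_n,t_{n+1}]$ the following hold.*

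- **(A)** *All space-time derivatives of order $k\geq0$ of the errors*
$$E_1=\tilde u_t-\tilde v_s,\qquad E_2=\tilde v_t-(\tilde\lambda\tilde u-\tilde u_{ss})_s$$
*are bounded by $C_k\varepsilon_n$.*
- **(B)** *$\|\tilde z\|_0\le C$, $\|\tilde z\|_k\le C_k\rho^{C_kn}$, and $\int_{t_n}^{t_{n+1}}(\|\tilde z\|_2+\|\tilde\lambda\|_{H^1})\,dt\le Cn2^{\sqrt n}$.*
- **(C)** *$\int_{I_n}|\tilde u_s(s,t_n)|^2ds\ge c$ for an interval $I_n\subset[0,2\rho^{-n/4}]$, and $\tilde\lambda(0,\cdot)$ takes both values $\pm c\rho^n$.*
- **(D)** *In the closed case, $|\int\tilde u\,ds|\le C\varepsilon_n$. In the clamped case, $\tilde u=e_1$ near both ends, $\tilde v(\pi,t)=0$ and $\tilde\lambda(-\pi,t)=0$.*

The proof occupies this section. Until its last paragraph, the walk stops after stage $\bar n$.

### 4.1 Packets

For each mode $j$ put $s_j=\rho^{-j/4}$ and $d_j=d_*s_j$. The constant $d_*$ is so small that the intervals $I_j=s_j+d_j[-\pi,\pi]$ are disjoint and $I_j\subset[s_j/2,2s_j]$.

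In the closed case we add an index $j=0$, with $s_0=\pi$, $d_0=0.9$ and $\omega_0=1$. It describes the rest of the loop and counts as retired from the start. Set
$$N_j=\sqrt{\omega_j},\qquad \alpha_j=N_j^{-1}d_j^{-1/2}\le C\rho^{-3j/8},\qquad h_j=(N_jd_j)^{-1}\le C\rho^{-j/4}.$$
Let $\mathcal Jw=e_1\times w$, and let $\mathsf P=-\mathcal J^2$ be the projection onto $e_1^\perp$. Outside the intervals $I_j$ take $u=e_1$ and $Y=0$. On $I_j$, with $x=(s-s_j)/d_j$, take
$$u=e_1+\alpha_je^{N_js\mathcal J}U_j(x,t),\qquad Y=\alpha_je^{N_js\mathcal J}W_j(x,t).$$
The *packet* $\Psi_j=(U_j,W_j)$ is supported in $|x|\le3$. On it, $\partial_s$ acts as $N_j\mathcal D$, where $\mathcal D=\mathcal J+h_j\partial_x$.

Let $\mathcal A_m$ be the Banach algebra of $2\pi$-periodic functions of $x$ with norm $\sum_k(1+|k|)^me^{|k|^{1/6}}|\hat\psi_k|$. It contains all functions of Gevrey class 2. Write $\|\Psi_j\|$ for the $\mathcal A_3$ norm. We work under the assumption
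$$\textstyle\sum_j\|\Psi_j\|\le C_0,\tag{4.1}$$
which will be closed by a bootstrap argument. It bounds $u$ and $Y$ in $H^1$.

*The function $\Lambda$.* Let $\mathcal H=H^1(\mathbb T)$ in the closed case, and $\mathcal H=\{\phi\in H^1(-\pi,\pi):\phi(-\pi)=0\}$ in the clamped case. The weak form of the last equation of (1.3) is
$$\mathfrak a(\Lambda,\phi):=\int(\Lambda_s\phi_s+|u_s|^2\Lambda\phi)\,ds=\int(\phi u)_s\cdot Y_s\,ds=:\mathfrak l(\phi)\qquad(\phi\in\mathcal H).\tag{4.2}$$
The form $\mathfrak a$ is uniformly coercive on $\{\phi(0)=0\}$. It is uniformly coercive on all of $\mathcal H$ in the clamped case, and also in the closed case if $c\le\int|u_s|^2\le C$. All three facts follow from $|\phi(s)-\phi(s')|\le C\|\phi_s\|_{L^2}$.

At first we prescribe a bounded value $\Lambda(0)=\Lambda_*$, and determine $\Lambda\in\mathcal H$ by imposing (4.2) only for $\phi(0)=0$. Let $\Phi$ be the solution with $\Lambda_*=1$ and $\mathfrak l=0$. Put $\mathcal C_1=\mathfrak l(\Phi)$ and $\mathcal C_2=\mathfrak a(\Phi,\Phi)$. Then
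$$\text{(4.2) holds for all }\phi\in\mathcal H\iff\mathcal C_2\Lambda_*=\mathcal C_1.\tag{4.3}$$

Since $\Lambda$ is bounded in $H^1$, the function $\psi=\Lambda-\Lambda_*$ is $O(\rho^{-j/8})$ on $I_j$. There it satisfies
$$\psi_{xx}=d_j|\mathcal DU_j|^2(\psi+\Lambda_*)+d_jU_j\cdot\mathcal D^2W_j+\alpha_je_1\cdot\partial_x^2W_j.$$
Let $\bar\chi$ be a Gevrey-2 cutoff equal to $1$ on $[-3,3]$ and supported in $(-\pi,\pi)$. Because $\psi$ is affine where $\bar\chi\ne1$, we get $\|\bar\chi\psi\|_{\mathcal A_2}\le C\|\bar\chi\psi\|_{\mathcal A_0}+C\rho^{-j/8}$. Absorb the high frequencies on the right, and bound the low ones by $\sup|\psi|$. This gives
$$\|\bar\chi(\Lambda-\Lambda_*)\|_{\mathcal A_2}\le C\rho^{-j/8}.\tag{4.4}$$
To justify the absorption, first use the submultiplicative weights $\min(e^{|k|^{1/6}},R)$, and then let $R\to\infty$. The same estimate, applied to the differentiated equations, shows that $\bar\chi\Lambda\in\mathcal A_2$ depends smoothly on $\Lambda_*$ and the packets.

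*The vector field.* On $I_j$, the evolution equations of (1.3) become $\dot\Psi_j=F_j=(F_j^1,F_j^2)$, where
$$\begin{aligned}F_j^1&=\omega_j\mathcal D^2(\Lambda U_j-W_j)+\omega_j\big[\alpha_j(|\mathcal DU_j|^2\Lambda+U_j\cdot\mathcal D^2W_j)+h_j^2e_1\cdot\partial_x^2W_j\big]e_1,\\ F_j^2&=\omega_j\mathcal D^2U_j+\Lambda F_j^1.\end{aligned}$$
By (4.4), $F_j=\omega_jA(\Lambda_*)\mathsf P\Psi_j+\mathcal N_j$ with
$$\|\mathcal N_j\|_{\mathcal A_0}\le C\omega_j\rho^{-j/8}\|\Psi_j\|,\qquad |\mathcal N_j(x)|\le C\omega_j\rho^{-j/8}\sum_{i\le2}|\partial_x^i\Psi_j(x)|.\tag{4.5}$$

### 4.2 A truncated evolution

Let $x_n=3-1/n$ and $\mu_n=\rho^{n/100}$. Let $\chi_n$ equal $1$ for $|x|\le\frac12(x_n+x_{n+1})$ and $0$ for $|x|\ge x_{n+1}$. We obtain it by Gevrey-2 mollification at a scale comparable to $n^{-2}$. Then $|\hat\chi_n(k)|\le Ce^{-c|k|^{1/2}/n}$, so $\|\chi_n\|_{\mathcal A_3}\le e^{C\sqrt n}$.

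Let $\mathcal S_n$ be the Fourier multiplier $\bar\chi(k/\mu_n)$, with $\bar\chi$ extended by zero to $\mathbb R$. Put $\mathcal T_n=\chi_n\mathcal S_n$. Then
$$\|\mathcal T_n\|_{\mathcal A_0\to\mathcal A_3}\le\rho^{n/25}.\tag{4.6}$$
In stage $n$ let $\mathcal T=\mathcal T_n$, except that for $n>n_0$ it passes from $\mathcal T_{n-1}$ to $\mathcal T_n$ by convex combination during the first step. Let $\beta_j$ rise from $0$ to $1$ during the first step in the life of $j$. Both transitions are affine rescalings of one smooth function that is constant near its endpoints.

In the closed case we need a family of Gevrey-2 unit fields $u^{\mathbf m}$, for $\mathbf m$ in a small closed ball of $\mathbb R^3$. They equal $e_1$ for $|s|\le\pi-1.8$ and satisfy $\int u^{\mathbf m}=\mathbf m$. To get them, normalize $u^0+\chi\mathbf a$, where $\chi\ge0$ is a Gevrey-2 bump on a curved part of the loop. Then apply the inverse function theorem in $\mathbf a\in\mathbb R^3$. The derivative $\int\chi(\mathrm{Id}-u^0\otimes u^0)$ is positive definite.

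Our parameters are an admissible $g$, numbers $\kappa\in[\kappa_0^{-1},\kappa_0]$ and $\gamma\in[-1,1]$, and, in the closed case, $\mathbf m$. We choose $\kappa_0$ so that $\mathcal C_2\in[2/\kappa_0,\kappa_0/2]$ when $u=u^{\mathbf m}$ (closed case) or $u=e_1$ (clamped case).

Take $X$ and the time $t$ from Proposition 3.3. Fix a Gevrey-2 function $\varphi$ supported in $[-1,1]$ with $\int\varphi^2=1$, and set
$$\Lambda_*=\Lambda^g+\gamma,\qquad \bar\Psi_j=\sqrt\kappa\,\varphi(x)\,\big(q_je_2,\ (p_j+\gamma q_j)e_2\big).$$
The shear $(q,p)\mapsto(q,p+\gamma q)$ conjugates $A(\Lambda)$ to $A(\Lambda+\gamma)$. So $\partial_t\bar\Psi_j=\omega_jA(\Lambda_*)\bar\Psi_j$.

Put $\hat u_j=e_1+\alpha_jU_j$ and $\Pi_j(F^1,F^2)=(F^1-(F^1\cdot\hat u_j)\hat u_j,\ F^2)$. We solve
$$\dot\Psi_j=\Pi_j\big[\omega_jA(\Lambda_*)\mathsf P\Psi_j+\mathcal T\mathcal N_j+\dot\beta_j\bar\Psi_j\big].\tag{4.7}$$
The last term is absent for $j=0$. All packets start at zero, except that packet $0$ starts from $u=u^{\mathbf m}$, $Y=0$.

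This is an ODE in a Banach space with locally Lipschitz right side. It preserves $|u|=1$, because $\partial_t|\hat u_j|^2$ is a multiple of $1-|\hat u_j|^2$. A packet vanishes before its life begins. At the start of stage $n$, all packets are supported in $|x|\le x_n$.

**Lemma 4.2.** *The solution exists up to the end of stage $\bar n$ and satisfies (4.1). While $j$ is live,*
$$\|\Psi_j-\beta_j\bar\Psi_j\|\le\rho^{-j/20}|X_j|.\tag{4.8}$$
*If $j$ is retired in stage $n$, then from the start of that stage onward $\Psi_j$ changes by at most $C\rho^{-(n-j)/2}$ times its norm at retirement. For $j\ne0$ that norm is at most $C\delta_j^2$.*

*Proof.* Assume (4.1), and let $\Xi=\Psi_j-\beta_j\bar\Psi_j$. On vectors orthogonal to $e_1$ we have $\Pi_j=\mathrm{Id}+O(\alpha_j)$. So (4.5) and (4.6) give, during the life of $j$,
$$\|\dot\Xi-\omega_jA(\Lambda_*)\mathsf P\Xi\|\le K_j\omega_j\rho^{-j/8+j/25}(\|\Xi\|+|X_j|).$$
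By Duhamel's formula and Proposition 3.3(b),
$$\sup\frac{\|\Xi\|}{|X_j|}\le e^{CL_j}\rho^{-j/8+j/25}\Big(1+\sup\frac{\|\Xi\|}{|X_j|}\Big).$$
This proves (4.8). At retirement $|X_j|\le\delta_j^2$, by Proposition 3.3(a).

For a packet that is retired in stage $n$,
$$\|\dot\Psi_j\|\le C\rho^{j+(n-j)/25}\|\Psi_j\|.\tag{4.9}$$
By (3.1) and $n-j>n^{3/5}$, the integral of this coefficient over stage $n$ and all later stages is at most $\rho^{-(n-j)/2}$.

These bounds improve (4.1), provided $C_0$ is large in terms of $V$, $\kappa_0$ and the family $u^{\mathbf m}$, and $n_0$ is then taken large. ∎

### 4.3 Choice of the parameters

We now arrange (4.3). Packet $j$ contributes to $\mathfrak a(\phi,\psi)$ and $\mathfrak l(\phi)$ the terms
$$\int|\mathcal DU_j|^2\phi\psi\,dx\qquad\text{and}\qquad-\int\phi\,U_j\cdot\mathcal D^2W_j\,dx+\int_{I_j}\phi_s\,e_1\cdot Y_s\,ds.$$
As forms on $\mathcal H$, the first two integrals are bounded quadratic functions of $\Psi_j$. The third is linear in $\Psi_j$, with norm at most $Ch_j\|\Psi_j\|$. For $j\neq 0$, the two contributions differ by $O(\rho^{-j/8})$ from
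$$\phi(0)\psi(0)\int|\mathsf PU_j|^2dx\qquad\text{and}\qquad\phi(0)\int\mathsf PU_j\cdot\mathsf PW_j\,dx.$$
Forms concentrated at $s=0$ do not change $\Phi$, so they simply add to $\mathcal C_2$ and $\mathcal C_1$. By coercivity, the $\mathcal C_i$ are Lipschitz functions of the forms.

Let $\mathcal C_i^{\rm ret}(\tau)$ be computed from the retired packets alone, and let $\bar{\mathcal C}_i$ be its value at the final time. In stage $n$, Lemma 4.2 gives
$$|\mathcal C_i^{\rm ret}-\bar{\mathcal C}_i|\le C\rho^{-n/2}+C\sum_{n_0/2\le j<n}\delta_j^4\rho^{-(n-j)/2}+C\sum_{j\ge n-n^{3/5}}\delta_j^4\le K_n\delta_n^4.$$
Add the live packets, using (4.8), and using Proposition 3.3(c) while $\beta_j\ne1$. In stages $n>n_0$ we obtain
$$\begin{aligned}\mathcal C_2-\bar{\mathcal C}_2&=\kappa|q|^2+O(K_n\delta_n^4),\\ \mathcal C_1-\bar{\mathcal C}_1&=\kappa(q\cdot p+\gamma|q|^2)+O(K_n\delta_n^4).\end{aligned}\tag{4.10}$$

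Define new parameters by
$$\kappa'=\bar{\mathcal C}_2,\qquad \gamma'=\bar{\mathcal C}_1/\bar{\mathcal C}_2,\qquad \mathbf m'=\mathbf m-\int u\,ds\Big|_{\text{final time}}.$$
Let $g'=0$ in stage $n_0$, and in later stages let
$$g_2'=\frac{\mathcal C_2-\bar{\mathcal C}_2}\kappa-|q|^2,\qquad g_1'=\frac{\mathcal C_1-\bar{\mathcal C}_1-\gamma(\mathcal C_2-\bar{\mathcal C}_2)}\kappa-q\cdot p.$$
By (4.10), $g'$ is admissible. By Lemma 4.2, $\kappa'$ stays in its range, while $\gamma'$ and $\mathbf m'$ tend to zero as $n_0\to\infty$.

The map from old to new parameters is continuous. For fixed $\bar n$ it is compact, since the functions $g'$ are uniformly Lipschitz on each step. Schauder's theorem gives a fixed point. At the fixed point, in stages $n>n_0$,
$$1+|q|^2+g_2=\mathcal C_2/\kappa,\qquad q\cdot p+g_1=(\mathcal C_1-\gamma\mathcal C_2)/\kappa.$$
Thus $\Lambda_*=\mathcal C_1/\mathcal C_2$, and (4.2) holds in full. In the closed case, $\int u\,ds=0$ at the final time. Also $\sup|u-u^0|\to0$ as $n_0\to\infty$.

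### 4.4 Proof of Proposition 4.1

Let $t_n$ be the start of stage $n$, and consider $n>n_0$. Now $\Lambda$ solves the uniformly coercive problem (4.2), so it is a smooth function of the packets. Therefore (4.7), together with $\dot X_j=\omega_jA(\Lambda(0,t)-\gamma)X_j$, is a smooth ODE. All derivatives of its right side are bounded by powers of $\rho^n$.

It follows that $u$, $Y$ and $\Lambda$ are smooth in $(s,t)$. Their derivatives of order $k$, and those of $\dot\Psi_j-F_j$, are at most $C_k\rho^{C_kn}$. Put
$$\tilde u=u,\qquad \tilde v=(\Lambda u-Y)_s,\qquad \tilde\lambda=\Lambda_t.$$
The elliptic equation says exactly that $\tilde u\cdot\tilde v_s=0$. Hence $\Pi_jF_j=F_j$, and
$$\dot\Psi_j-F_j=\Pi_j\big[(\mathcal T-1)\mathcal N_j+\dot\beta_j\bar\Psi_j\big].\tag{4.11}$$

*Proof of (A).* The last term of (4.11) is $O(\rho^n\varepsilon_n^3)$ by Proposition 3.3(c). For $m\in\{n-1,n\}$ write
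$$1-\mathcal T_m=\chi_m(1-\mathcal S_m)+(1-\chi_m).$$
By (4.5), $\|(1-\mathcal S_m)\mathcal N_j\|_\infty\le C\omega_j\exp(-\mu_m^{1/6})$.

For the other part use the weight
$$\mathsf w(x)=\exp\Big(c_0\big(\mu_n\operatorname{dist}(x,[-x_m,x_m])\big)^{1/2}\Big).$$
The $i$-th derivative of the kernel of $\mathcal S_n$ is $O(\mu_n^{i+1}e^{-c|\mu_nx|^{1/2}})$ for $i\le 2$. So for small $c_0$, in stages $n-1$ and $n$, the operator $\mathcal T$ maps $\mathsf w$-weighted $C^0$ to $\mathsf w$-weighted $C^2$ with norm at most $\rho^{n/25}$.

At time $t_m$, the packet $\Psi_j$ is supported where $\mathsf w=1$. So is the source $\dot\beta_j\bar\Psi_j$. By the pointwise bound in (4.5), (3.1) and Gronwall's inequality, the weighted $C^2$ norm of $\Psi_j$ stays below $\exp(K_n)$ until $t_{n+1}$. Therefore
$$\|(1-\chi_m)\mathcal N_j\|_\infty\le C\omega_j\exp\big(K_n-c\mu_n^{1/2}/n\big).$$
Since $\mu_n$ grows exponentially in $n$, we conclude that (4.11) is $O(\varepsilon_n^2)$ uniformly.

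Thus $E_1$ and $E'=Y_t-u_{ss}-\Lambda\tilde v_s$ are $O(\varepsilon_n^2)$, and $E_2=(\Lambda E_1-E')_s$. Interpolating with the bounds $C_k\rho^{C_kn}$ on higher derivatives gives (A).

*Proof of (B).* Only the integral bound remains. From the ansatz, the elliptic equation and its time derivative,
$$\|\tilde z\|_2\le C\big(\|u\|_{H^3}+\|Y\|_{H^3}\big)\le C+C\sum_j\omega_j\|\Psi_j\|,$$
$$\|\Lambda_t\|_{H^1}\le C\big(\|u_t\|_{H^1}+\|Y_t\|_{H^1}\big)\le C\sum_j\|\dot\Psi_j\|.$$
On a step $a\to b$, the packets $a$ and $b$ contribute $O(\omega_a)$ to these sums. The other live packets contribute at most $K_n\delta_n^2\omega_a$. By (4.9), the retired packets contribute at most $C\rho^{n-24n^{3/5}/25}\le\omega_a$. So each of the at most $C2^{\sqrt n}$ steps contributes $O(L_n)$ to the integral.

*Proof of (C).* At $t_n$ the resting mode is $n$. By (4.8), $\int_{I_n}|u_s|^2ds=\int|\mathcal DU_n|^2dx$ is close to $\kappa V^2$. During the first oscillation of stage $n$, the function $\Lambda(0,t)-\gamma$ is uniformly close to the nonconstant periodic function of the simple mode $n$. So it rises and falls by a fixed amount within time $C\rho^{-n}$.

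*Proof of (D).* In the closed case, integrate $\frac d{dt}\int u=\int E_1$ backward from the final time. In the clamped case, (4.2) includes $\Lambda(-\pi)=0$ and $\Lambda_s(\pi)=0$.

Finally let $\bar n\to\infty$. All bounds are uniform. Along a subsequence, each $t_n$ converges, and the functions converge in $C^\infty$ on compact time intervals starting from stage $n_1=n_0+2$. By (3.1), $T=\lim t_n$ is finite. ∎

## 5. Exact solutions

In this section a *solution* is a triple $(u,v,\lambda)$ on $\mathbb T$ with
$$u_t=v_s,\qquad v_t=(\lambda u-u_{ss})_s,\qquad |u|=1,\qquad \textstyle\int u\,ds=0.$$
It determines a closed solution of (1.1) with $f=0$, through $r_s=u$ and $r_t=v$. Differentiating $u\cdot v_s=0$ in time gives
$$(-\partial_s^2+|u_s|^2)\lambda=|v_s|^2+3|u_{ss}|^2+4u_s\cdot u_{sss}.\tag{5.1}$$
The operator on the left is coercive, since $\int|u_s|^2\ge2\pi$. Constants may depend on a bound for the energy norm $\|z\|_0$.

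We use Theorem 1.1 of Burchard and Thomas [3]. For $m\ge\frac12$, periodic data $(u,u_t)\in H^{m+2}\times H^m$ with $|u|=1$ and $u\cdot u_t=0$ generate a unique local solution of $u_{tt}=(\lambda u-u_{ss})_{ss}$, $|u|=1$. It is continuous in time with values in that space. Its existence time depends only on the norm of the data.

**Lemma 5.1.** *Solutions satisfy $\|\lambda\|_{H^1}\le C\|z\|_2$ and, for $k\ge4$,*
$$\|z(t)\|_k\le C_k\|z(t')\|_k\exp\Big(C_k\Big|\int_{t'}^t\|z\|_2\Big|\Big).$$
*Consequently, a solution with smooth data continues smoothly, in either time direction, as long as $\|z\|_2$ stays bounded.*

*Proof.* Let $\Theta=1+\|(u_s,v)\|_\infty$. Interpolation with the energy gives, for $m\ge1$,
$$\Theta\lesssim\|z\|_m^{1/(2m)},\qquad \Theta\|z\|_{m-1}\lesssim\|z\|_m^{1-1/(2m)}.\tag{5.2}$$
The right side of (5.1) has $L^1$ norm $O(\|z\|_2)$, which proves the first claim. Induction in (5.1), with the standard product estimate, gives $\|\lambda\|_{H^m}\lesssim\Theta\|z\|_m$ for $m\ge2$.

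Let $\nabla$ and $\nabla_t$ denote $\partial_s$ and $\partial_t$ followed by projection onto $u^\perp$. Then
$$\nabla_tu_s=\nabla v_s,\qquad \nabla_tv_s=-\nabla^3u_s+\nabla(|u_s|^2u_s)+3(u_s\cdot\nabla u_s)u_s+2\lambda_su_s+\lambda\nabla u_s.$$
Also $[\nabla_t,\nabla]\xi=(\xi\cdot u_s)v_s-(\xi\cdot v_s)u_s$ for $\xi\perp u$. So $\xi_1=\nabla^ku_s$ and $\xi_2=\nabla^{k-1}v_s$ satisfy
$$\nabla_t\xi_1=\nabla^2\xi_2+R_1,\qquad \nabla_t\xi_2=-\nabla^2\xi_1+R_2.$$
Apart from factors of $u$, each term of $R_1$ and $R_2$ is of one of two kinds.

- It has $d\ge3$ factors from $(u_s,v)$, carrying $m=k+3-d$ derivatives in total. Its $L^2$ norm is $\lesssim\Theta^{d-1}\|z\|_m$.
- It has one factor $\lambda$ and $d\ge1$ factors from $(u_s,v)$, carrying $m=k+1-d$ derivatives in total. Its $L^2$ norm is $\lesssim\|\lambda\|_\infty\Theta^{d-1}\|z\|_m+\Theta^d\|\lambda\|_{H^m}$.

By (5.2), both bounds are $\lesssim\|z\|_2\|z\|_k$. The principal terms cancel in the energy identity, so
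$$\Big|\frac d{dt}\big(\|\xi_1\|_{L^2}^2+\|\xi_2\|_{L^2}^2\big)\Big|\lesssim\|z\|_2\|z\|_k^2.$$
When $z$ is only continuous in $\|\cdot\|_k$, this is justified by mollifying in an orthonormal frame of $u^\perp$ and using Friedrichs' commutator lemma. Finally, (5.2) shows that $1+\|\xi_1\|_{L^2}+\|\xi_2\|_{L^2}$ is comparable to $\|z\|_k$. Gronwall's inequality and the local theorem finish the proof. ∎

**Lemma 5.2.** *Let $(z,\lambda)$ be a smooth solution on a time interval $J$. Let $(\tilde z,\tilde\lambda)$ be smooth, with $\|\tilde z\|_0$ bounded, $|\tilde u|=1$ and $\tilde u\cdot\tilde v_s=0$. Define $E=(E_1,E_2)$ as in Proposition 4.1, and put $\mathcal Z=\|z\|_2+\|\tilde z\|_2+\|\tilde\lambda\|_{H^1}$. Then for $t,t'\in J$,*
$$\|(z-\tilde z)(t)\|_0\le C\Big(\|(z-\tilde z)(t')\|_0+\int_J\|E\|_0\Big)\exp\Big(C\int_J\mathcal Z\Big).$$

*Proof.* Write $(\bar u,\bar v)=z-\tilde z$. Solve $\psi_{ss}-|u_s|^2\psi=\bar u\cdot\tilde v_s$. Then
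$$\|\psi\|_{H^1}\le C\|\bar u\|_{H^1},\qquad \|\psi\|_{H^3}\le C\mathcal Z\|\bar u\|_{H^1}.$$
Put $\xi=\bar v+(\psi u)_s$. Then $u\cdot\xi_s=0$, so $\xi$ is orthogonal to every field $(\phi u)_s$. This removes $\lambda-\tilde\lambda$ and $\psi_t$ from the energy identity, which becomes
$$\frac12\frac d{dt}\int(|\xi|^2+|\bar u_s|^2)=\int\xi\cdot\big[(\tilde\lambda\bar u+\psi v_s)_s-E_2\big]-\int\bar u_s\cdot\big[(\psi u)_{sss}+\partial_sE_1\big].$$
Also $\frac12\frac d{dt}\int|\bar u|^2=-\int(\bar u_s\cdot\bar v+\bar u\cdot E_1)$. The quantity $\mathcal E=\|\xi\|_{L^2}^2+\|\bar u\|_{H^1}^2$ is comparable to $\|z-\tilde z\|_0^2$. The bounds on $\psi$ give
$$|\dot{\mathcal E}|\le C\mathcal Z\mathcal E+C\|E\|_0\mathcal E^{1/2},$$
and Gronwall's inequality applies. ∎

### Proof of Theorem 1

Take $\tilde z$ from Proposition 4.1 in the closed case. We first correct its value at $t_n$. Since $\tilde u$ is close to $u^0$, (D) and the inverse function theorem give a vector $\mathbf a=O(\varepsilon_n)$ such that $u=(\tilde u+\mathbf a)/|\tilde u+\mathbf a|$ has mean zero. Put $v=\tilde v+(\psi u)_s$, where $\psi_{ss}-|u_s|^2\psi=-u\cdot\tilde v_s$. These smooth data satisfy $u\cdot v_s=0$. They are within $C_k\varepsilon_n^{1/2}$ of $\tilde z(t_n)$ in every norm $\|\cdot\|_k$.

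For $t<t_n$, let $z^n$ be the exact solution with these final data. For $t\ge t_n$, let $z^n=\tilde z$. We claim that if $n_2$ is large, then for all $n\ge n_2$ the function $z^{n+1}$ is defined on $[t_{n_2},T)$ and satisfies there
$$\|z^{n+1}-z^n\|_k\le C_k\varepsilon_n^{1/5}\qquad\text{for every }k.\tag{5.3}$$

We argue by induction. Since $z^{n_2}=\tilde z$ on this interval, the earlier cases of (5.3) give $\|z^n-\tilde z\|_2\le\frac14$. Continue $z^{n+1}$ backward from $t_{n+1}$ as long as $\|z^{n+1}-\tilde z\|_2\le1$. On that interval, Lemma 5.1 and (B) give
$$\|z^n\|_k+\|z^{n+1}\|_k\le\exp(C_kn^22^{\sqrt n}).$$
Apply Lemma 5.2 first above $t_n$, where the error is bounded by (A), and then below $t_n$, where the error is zero. It gives
$$\|z^{n+1}-z^n\|_0\le\varepsilon_n^{1/2}\exp(Cn^22^{\sqrt n}).$$
Since $\varepsilon_n=\exp(-n^32^{\sqrt n})$, interpolation between $\|\cdot\|_0$ and $\|\cdot\|_{2k}$ yields (5.3), with constants independent of $n_2$. In particular $\|z^{n+1}-\tilde z\|_2\le\frac12$. By Lemma 5.1 the solution reaches $t_{n_2}$. This proves the claim.

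By (5.3), the $z^n$ converge in every Sobolev norm to an exact solution $z$ on $[t_{n_2},T)$. The equations and (5.1) make it smooth in time as well. On $[t_n,t_{n+1}]$ we have $\|z-\tilde z\|_k\le C_k\varepsilon_n^{1/5}$.

Differentiating $\tilde u\cdot\tilde v_s=0$ in time shows that $(\tilde z,\tilde\lambda)$ satisfies (5.1) up to $O(\rho^{Cn}\varepsilon_n)$. Hence $\|\lambda-\tilde\lambda\|_{H^1}\to0$ as $t\uparrow T$. Properties 1 and 2 now follow from (C).

The curves are embedded because their tangents are uniformly close to $u^0$. Translating $t_{n_2}$ to $0$ completes the proof. ∎

### Proof of Theorem 2

Take Proposition 4.1 in the clamped case, and translate $t_{n_1}$ to $0$. Let $\beta(t)\in[0,1]$ be smooth, equal to $0$ near $t=0$ and to $1$ for $t\ge T/2$. Set
$$u=\frac{e_1+\beta(\tilde u-e_1)}{|e_1+\beta(\tilde u-e_1)|},\qquad r(s,t)=-\int_s^\pi u\,ds',\qquad \lambda=\beta\tilde\lambda,$$
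and define $f$ by (1.1). By (D), the conditions (1.2) hold. The force vanishes near $t=0$, and for $t\ge T/2$,
$$f=E_2-\int_s^\pi\partial_tE_1\,ds'.$$
By (A), all derivatives of $f$ tend to zero as $t\uparrow T$. So $f$ extends by zero to a smooth function. Properties 1 and 2 follow from (C).

For uniqueness, repeat the proof of Lemma 5.2, with $z$ our solution and $\tilde z$ any other smooth solution. The force cancels. Impose $\psi(-\pi)=\psi_s(\pi)=0$. Since $u=e_1$ near the ends, we have $\xi=\xi_s=0$ at $s=\pi$. At $s=-\pi$, the quantities $\bar u_s$, $\bar u_{ss}$, $\lambda-\tilde\lambda$ and $\psi_t$ all vanish. So there are no boundary terms, and Gronwall's inequality gives $z=\tilde z$. ∎
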